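# Critical points of eigenfunctions of real-analytic metrics: no universal bound, and the Bézout bound almost surely

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buhovsky, Logunov and Sodin asked whether, for a real-analytic metric, the number of isolated critical points of a Laplace eigenfunction has an asymptotic upper bound in terms of the eigenvalue. We show that it does not in any dimension $n\ge3$. Analytic metrics with simple spectrum and arbitrarily fast growth of this number are dense near the flat metric on $\mathbb T^n$. On $S^n$, $n\ge3$, we show that the Betti numbers of nodal sets can also grow arbitrarily fast. In the opposite direction, on every closed analytic manifold of dimension $n\ge2$, almost every analytic metric satisfies the Bézout bound $O(\lambda^{n/2})$.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian $n$-manifold. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta_g$, with real orthonormal eigenfunctions $u_j$.

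When $g$ is real-analytic, $u_j$ behaves in many ways like a polynomial of degree $\sqrt{\lambda_j}$ (Donnelly–Fefferman [DF]). Bézout's theorem then suggests that $u_j$ has $O(\lambda_j^{n/2})$ isolated critical points, an order attained on flat tori. Zelditch [Ze] records this prediction and notes that no rigorous result in this direction was known, even for analytic metrics.

### Previous results

- Yau [Y] asked how the number of critical points grows. It can stay bounded along a subsequence on $\mathbb T^2$ (Jakobson–Nadirashvili [JN]). It tends to infinity on all other closed orientable surfaces (Gu–Yau [GY]).
- Buhovsky, Logunov and Sodin [BLS] constructed a *smooth* metric on $\mathbb T^2$ with a sequence of eigenfunctions having infinitely many isolated critical points. For analytic metrics the number is finite, and they asked whether it has an asymptotic upper bound in terms of the eigenvalue.
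- For each $N$ there are metrics with a low eigenfunction having $N$ critical points [EP, Zh], including analytic ones (Bérard–Charron–Helffer [BCH]). These metrics depend on $N$, so they do not decide the asymptotic question.
- Bézout and Courant bounds hold for *coarse* counts, which discard small oscillations (Buhovsky–Payette–Polterovich–Polterovich–Shelukhin–Stojisavljević [B+], extending [PS]). The paper [B+] also gives a smooth metric on $\mathbb T^4$ for which complements of nodal sets have infinite first Betti number. It asks whether such Betti numbers are $O(F(\lambda))$, for some function $F$, when the metric is analytic. Koirala [Ko] showed that the frequency of a harmonic function in a ball does not bound the topology of its nodal set.
- For generic metrics the eigenfunctions are Morse (Uhlenbeck [U]). This gives no bound on the number of critical points.

### New results

For a real scalar or matrix function on $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, put
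$$\|F\|_r=\sum_{\xi\in\mathbb Z^n}|\hat F(\xi)|e^{r|\xi|_1},$$
using the operator norm for matrices. The functions of finite norm form a Banach algebra $\mathcal A_r$ of analytic functions. Throughout, $f:[0,\infty)\to[0,\infty)$ is an arbitrary increasing function.

**Theorem A.** *Let $n\ge3$ and $0<r<R$. There is $\varepsilon=\varepsilon(n,r,R)>0$ such that every metric $g_0$ on $\mathbb T^n$ with $\|g_0-I\|_R<\varepsilon$ is a limit in $\mathcal A_r$ of metrics with the following properties.*

1. *All eigenvalues are simple and all nonconstant eigenfunctions are Morse.*
2. *For infinitely many $j$, with a suitable sign of $u_j$ and constant $c_j$, the set $\{u_j>c_j\}$ has more than $f(\lambda_j)$ components. In particular, $u_j$ has more than $f(\lambda_j)$ nondegenerate local maxima.*

This answers the question of [BLS] negatively in every dimension $n\ge3$. Since $u_j-c_j$ is a sum of two eigenfunctions, it also rules out any Courant-type bound for such sums on analytic manifolds of these dimensions.

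**Theorem B.** *Let $n\ge3$. Arbitrarily $C^\infty$-close to the round metric on $S^n$ there is an analytic metric with eigenfunctions $u$, of arbitrarily large eigenvalue $\lambda$, such that $0$ is a regular value of $u$,*
$$b_1(\{u>0\})>f(\lambda),$$
*and $u$ has more than $f(\lambda)$ nondegenerate critical points.*

By Alexander duality, $b_{n-2}(\{u=0\})>f(\lambda)$. So on $S^3$ the total genus of the nodal surfaces can grow arbitrarily fast. This answers the question of [B+] negatively.

For the positive result, let $g$ be an analytic metric on $M$, and fix an analytic embedding $X:M\to\mathbb R^D$. Write $\odot$ for the symmetrized product. For $\alpha=(\beta,a,b)$, with $\beta\in\mathbb N_0^D$ and $1\le a\le b\le D$, put $|\alpha|=|\beta|$ and
$$h_\alpha=\varepsilon^{1+|\beta|}X^\beta\,dX_a\odot dX_b,\qquad g_t=g+\sum_\alpha t_\alpha h_\alpha .$$
Take any $\varepsilon>0$ so small that, whenever all $|t_\alpha|\le2$, the tensors $g_t$ are uniformly positive and extend holomorphically, with uniform bounds, to a fixed complex neighbourhood of $M$. Let the $t_\alpha$ be independent and uniform in $[-1,1]$.

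**Theorem C.** *Let $n\ge2$. There is a constant $C$ such that almost surely $g_t$ has simple spectrum, its nonconstant eigenfunctions are Morse, and*
$$\#\{x:du_j(x)=0\}\le C\lambda_j^{n/2}\qquad\text{for all large }j.$$

By the Morse inequalities, the same bound holds for the total Betti number of $M\setminus\{u_j=c\}$, for every $c$. Thus the counterexamples in Theorem A are dense near the flat metric but have probability zero.

We do not settle whether a bound on critical points holds for *every* analytic surface.

### Sources of ideas

Theorems A and C parallel results on periodic orbits by Kaloshin [Ka], Kaloshin–Hunt [KH] and Asaoka [As]. From [As] we take the idea of turning a KAM torus into a torus of periodic orbits. Prescribing an eigenfunction and solving for the metric appears in [BCH]. The degree argument in §4 is in the spirit of [BLS], and the local picture of the handles there resembles that of [Ko].

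## 2. First variation

Put
$$T_\lambda(u,v)=du\odot dv-\tfrac12\big(\langle du,dv\rangle-\lambda uv\big)g,\qquad \langle T,h\rangle=\int_M\langle T,h\rangle_g\,dV_g .$$
Along a line of metrics $g+\sigma h$, the eigenvalues and eigenfunctions can be arranged in analytic branches (Rellich; see [K, Ch. VII]). Differentiating the weak eigenvalue equation along a branch gives, for every distribution $v$,
$$\langle\dot u,(-\Delta-\lambda)v\rangle-\dot\lambda\langle u,v\rangle=\langle T_\lambda(u,v),h\rangle. \tag{1}$$
Hence the branches issuing from an eigenspace $E$ start at eigenvectors of the form
$$M_h(u,v)=-\langle T_\lambda(u,v),h\rangle\qquad(u,v\in E),$$
and their slopes $\dot\lambda$ are its eigenvalues.

## 3. Proof of Theorem A

We first perturb the metric so that $\mathbb T^n$ is foliated by closed geodesics. The amplitude of a wave travelling along them can then be multiplied by any function on the space of these geodesics. We use this freedom to create a circle of maxima, break the circle into many maxima, and correct the metric so that the wave is an exact eigenfunction.

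Say that $u$ *has $N$ peaks* if there are a constant $c$ and disjoint open sets $U_1,\dots,U_N$ with
$$\max_{\partial U_i}u<c<\sup_{U_i}u .$$
This condition is $C^0$-open. It implies that $\{u>c\}$ has at least $N$ components.

### 3.1. A normal form

Fix a Diophantine vector $\omega\in\mathbb R^n$, and let
$$\mathcal N_r=\{g=g^{\mathsf T}:\ \|g-I\|_r<\tfrac12,\ \ g(\theta)\omega\text{ is independent of }\theta\}.$$
This is an open subset of a Banach space. Truncating Fourier series shows that trigonometric polynomials are dense in it.

We use Kolmogorov's theorem [Kol, LGJV] in the following form. Let
$$H_0=\text{const}+\omega\cdot J+\tfrac12Q(\theta)J\cdot J$$
be real-analytic and bounded for $|\operatorname{Im}\theta|_\infty<R$, $|J|<1$, and let the mean of $Q$ be invertible. Every real-analytic $H$ close enough to $H_0$ on this domain has an invariant torus $\theta\mapsto(\Phi(\theta),J(\theta))$, on which its flow is $\theta\mapsto\theta+t\omega$. For any fixed smaller strip, $\Phi-\mathrm{id}$ is holomorphic there and tends uniformly to $0$ as $H\to H_0$.

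**Lemma 1.** *Let $g_1\in\mathcal N_R$ and $r<R$. Every metric $g$ close enough to $g_1$ in $\mathcal A_R$ has a pullback $\Phi^*g\in\mathcal N_r$. As $g\to g_1$, we have $\Phi-\mathrm{id}\to0$ and $\Phi^*g\to g_1$ in $\mathcal A_r$.*

*Proof.* Put $c=g_1\omega$. At momentum $c+J$, the geodesic Hamiltonian of $g_1$ is $\frac12\omega\cdot c+\omega\cdot J+\frac12g_1^{-1}J\cdot J$. Kolmogorov's theorem gives $\Phi$ such that the lines $\theta+t\omega$ are geodesics of $g'=\Phi^*g$.

Their squared speed $\omega\cdot g'\omega$ is constant along these dense lines, so it is constant on $\mathbb T^n$. The geodesic equation now reads $\partial_\omega(g'\omega)=\frac12\nabla(\omega\cdot g'\omega)=0$. Hence $g'\omega$ is constant. The convergence statements follow from Cauchy estimates in an intermediate strip. ∎

### 3.2. Arbitrarily many peaks at one eigenvalue

**Proposition 2.** *Let $g_1\in\mathcal N_R$ be a trigonometric polynomial, and let $\delta>0$. There are arbitrarily large $\lambda$ with the following property. For every $N\ge2$, some metric $\tilde g$ with $\|\tilde g-g_1\|_R<\delta$ has an eigenfunction with eigenvalue $\lambda$ and $N$ peaks.*

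*Proof.* **Step 1: closing the geodesics.** Let $c=g_1\omega$. Choose $p\in\mathbb Z^n$ and $s>0$ with $sp$ close to $c$. Choose a primitive $e\in\mathbb Z^n$ with $p\cdot e=0$.

In a basis of $\mathbb Z^n$ starting with $e$, write $\omega=(\omega_1,\omega')$; here $\omega'\ne0$. Since $n-1\ge2$, there are arbitrarily long primitive vectors $v'\in\mathbb Z^{n-1}$ with direction arbitrarily close to that of $\omega'$. Put
$$v_0=\big(\lfloor\omega_1|v'|/|\omega'|\rfloor,\ v'\big).$$
Then $(v_0,e)$ extends to a basis of $\mathbb Z^n$, and a positive multiple $v_1$ of $v_0$ is close to $\omega$.

Choose a constant matrix $L$ near $I$ with $Lv_1=\omega$, and a small constant symmetric matrix $E$ with $Ev_1=sp-L^{\mathsf T}c$. Put
$$g_2=L^{\mathsf T}g_1L+E,\qquad v=v_1/s,\qquad \kappa=p\cdot v .$$
Then $g_2v=p$, so $\kappa>0$. The trigonometric polynomial $g_2$ is close to $g_1$, so $\|g_2-I\|_{R'}<\frac12$ for some $R'>R$.

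Next put
$$g=\kappa^{-1}p\otimes p+e^{\sigma}\big(g_2-\kappa^{-1}p\otimes p\big),$$
where $-(n-1)\sigma$ is a far tail of the Fourier series of $\log\det g_2\in\mathcal A_{R'}$. Then $\det g=e^{(n-1)\sigma}\det g_2$. We have obtained a metric with $\|g-g_1\|_R<\delta/2$ and $\|g-I\|_{R'}<\frac12$ such that
$$gv=p,\qquad b:=-\tfrac14\log\det g\ \text{ is a trigonometric polynomial.}$$
These choices are now fixed.

Let $(t,y_1,\dots,y_{n-1})$ be the angular coordinates dual to the basis $(v_0,e,\dots)$. Write $y=(y_1,y')$ and $x=p\cdot\theta$. Every function of $y$ is annihilated by $\partial_v$.

The form $x$ is a linear combination of $t$ and $y'$, with nonzero coefficient of $t$. So for a small $\rho\in(0,\frac12)$, $(x,y_1,y')$ are coordinates on an embedded tube
$$|x|\le\rho,\qquad |y'|\le\rho,\qquad y_1\in\mathbb R/2\pi\mathbb Z .$$
In these coordinates $b$ is entire and periodic in $y_1$.

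**Step 2: the function.** For a large integer $k$ we take
$$u=A\cos kx,\qquad A=e^{b+\phi(y)},$$
with $\phi$ chosen as follows.

Fix $S>R'|y_1|_1$, where $|y_1|_1$ is the norm of the integer linear form $y_1$. The equation $\partial_xu=0$ reads $k\tan kx=\partial_xb(x,y)$. With $x=k^{-2}z$, it is holomorphic in the parameter $k^{-2}$, and at $k^{-2}=0$ it becomes $z=\partial_xb(0,y)$.

For large $k$, the implicit function theorem therefore gives a solution $x=X_k(y)=O(k^{-2})$. It is holomorphic near $\{|\operatorname{Im}y_1|\le S,\ |y'|\le1\}$, periodic in $y_1$, and real for real $y$. The functions
$$\beta_k(y)=b(X_k(y),y)+\log\cos kX_k(y)$$
are uniformly bounded on this set. Define
$$\phi_k(y)=-\beta_k(y_1,0)-\sum_{i\ge2}\partial_i\beta_k(y_1,0)\sin y_i-K\sum_{i\ge2}(1-\cos y_i).$$
By the choice of $S$, these functions on $\mathbb T^n$ are bounded in $\mathcal A_{R'}$. We fix $K$, independent of $k$, so that $\beta_k+\phi_k\le-|y'|^2$ for real $y$ with $|y'|\le\rho$. Equality holds at $y'=0$.

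Given $N$, put $\phi=\phi_k+\eta\cos Ny_1$, where $0<\eta<\rho^2$ and $\|\eta\cos Ny_1\|_{R'}\le1$. Then
$$\|\log A\|_{R'}\ \text{ is bounded independently of } k\text{ and }N. \tag{2}$$

For large $k$, the function $b+\log\cos kx$ is strictly concave in $x$ on $|x|<\pi/2k$, with maximum $\beta_k(y)$. On this part of the tube we get
$$\log u\le\eta\cos Ny_1-|y'|^2,$$
with equality when $y'=0$ and $x=X_k(y)$. So $u$ has $N$ peaks, at level $1$, in the sets
$$U_i=\{|x|<\pi/2k,\ \ |y_1-2\pi i/N|<\pi/N,\ \ |y'|<\rho\}.$$

**Step 3: making $u$ an exact eigenfunction.** Here $\nabla$ and $\operatorname{div}$ are Euclidean. Put $w=\sqrt{\det g}=e^{-2b}$ and $B=wg^{-1}$, so that $\Delta_g=w^{-1}\operatorname{div}B\nabla$. Since $n\ge3$, any positive matrix $B$ arises in this way from a metric, namely
$$w=(\det B)^{1/(n-2)},\qquad g=wB^{-1}. \tag{3}$$
We have $Bp=wv$ and $\partial_v(wA^2)=\partial_ve^{2\phi}=0$. The terms containing $\sin kx$ therefore cancel, and
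$$\operatorname{div}(B\nabla u)=\big(\operatorname{div}(B\nabla A)-\kappa k^2wA\big)\cos kx .$$

We correct $B$ by a divergence-free tensor, which avoids any loss of derivatives. For $\xi\in\mathbb Z^n$, let $\Pi(\xi)$ be the orthogonal projection onto $\{p,\xi\}^\perp$, divided by its rank. The rank is positive because $n\ge3$. The Fourier multiplier $\Pi$ is bounded on $\mathcal A_R$. It maps a real function $\tau$ to a real symmetric matrix function satisfying
$$(\Pi\tau)p=0,\qquad\operatorname{div}\Pi\tau=0,\qquad\operatorname{tr}\Pi\tau=\tau .$$
Consequently $\operatorname{div}(\Pi\tau\,\nabla u)=\operatorname{tr}(\Pi\tau\,\nabla^2A)\cos kx$.

Let $\tilde g$ and $w(\tau)$ be the metric and density that (3) assigns to $B+\Pi\tau$. The equation $-\Delta_{\tilde g}u=\kappa k^2u$ holds provided
$$w(\tau)-w=-\frac1{\kappa k^2}\,\frac{\operatorname{div}(B\nabla A)+\operatorname{tr}(\Pi\tau\,\nabla^2A)}{A}. \tag{4}$$
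The map $\tau\mapsto w(\tau)$ is analytic near $0\in\mathcal A_R$, and
$$(n-2)\,w'(0)\tau=\operatorname{tr}(g\,\Pi\tau)=\tau+\operatorname{tr}\big((g-I)\Pi\tau\big).$$
The last term has norm at most $\frac12\|\tau\|_R$, since each $\Pi(\xi)$ is nonnegative with trace one. So $w'(0)$ is invertible.

By (2), the right side of (4) is an affine map of $\tau\in\mathcal A_R$ whose constant and linear parts are $O(k^{-2})$, uniformly in $N$. The contraction principle gives a solution with $\|\tau\|_R=O(k^{-2})$, uniformly in $N$. Thus $\lambda=\kappa k^2$ works for every large $k$. ∎

### 3.3. Making the eigenvalue simple

**Lemma 3.** *Let $u$ be an eigenfunction, with eigenvalue $\lambda>0$, of an analytic metric $g$ on $\mathbb T^n$, $n\ge3$. There is a trigonometric polynomial $h$ such that, for small $\sigma\ne0$, the metric $g+\sigma h$ has a simple eigenvalue tending to $\lambda$, with an eigenfunction tending to $u$ as $\sigma\to0$.*

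*Proof.* Let $E$ be the eigenspace. Let $V$ be the space of symmetric trigonometric polynomials $h$ with $M_h(u,\cdot)=0$ on $E$. We claim that for each $v\in E\setminus\mathbb Ru$, some $h\in V$ has $M_h(v,v)\ne0$.

Otherwise, linear algebra gives $v'\in E$ with $T_\lambda(v,v)=T_\lambda(u,v')$. That is,
$$dv\otimes dv-du\odot dv'=\mu g,\qquad 2\mu=|dv|^2-\langle du,dv'\rangle-\lambda(v^2-uv').$$
Evaluating on a nonzero vector in $\ker du\cap\ker dv$ gives $\mu=0$. Taking the trace then gives $v^2=uv'$. Where $u\ne0$, substituting $v'=v^2/u$ yields $(dv-\frac vu\,du)^{\otimes2}=0$. So $v/u$ is locally constant, and analyticity gives $v\in\mathbb Ru$. This contradiction proves the claim.

Choose $h\in V$ with $M_h$ of maximal rank. If $\ker M_h$ contained some $v\notin\mathbb Ru$, adding a small multiple of the tensor given by the claim would increase the rank. So $\ker M_h=\mathbb Ru$. By §2, exactly one branch has slope zero, and it starts at $u$. ∎

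### 3.4. Conclusion

We may enlarge $f$ to make it continuous. Fix $r<r_1<R$, and define two open subsets of $\mathcal N_{r_1}$:

- $\mathcal O_m$ consists of the metrics with a simple eigenvalue $\lambda>m$ that has an eigenfunction with more than $f(\lambda)$ peaks.
- $\mathcal P_m$ consists of the metrics for which $\lambda_1,\dots,\lambda_m$ are simple and have Morse eigenfunctions.

Both sets are dense. Indeed, a trigonometric polynomial $g_1\in\mathcal N_{r_1}$ lies in $\mathcal N_{r_2}$ for some $r_2>r_1$. By Proposition 2 and Lemma 3, it is a limit in $\mathcal A_{r_2}$ of metrics with the first property. It is also a limit of metrics with the second, by Theorem C with $X=(\cos\theta_i,\sin\theta_i)_{i\le n}$ and $\varepsilon\to0$. (The proof of Theorem C in §5 is independent of this section.) Both properties are invariant under isometries, so Lemma 1 moves the approximating metrics into $\mathcal N_{r_1}$.

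By Baire's theorem, the metrics with both properties in Theorem A are residual in $\mathcal N_{r_1}$.

Finally, let $\|g_0-I\|_R$ be small. Lemma 1 gives $\Phi^*g_0\in\mathcal N_{r_1}$, with $\Phi$ so close to the identity that pullback by $\Phi^{-1}$ is bounded from $\mathcal A_{r_1}$ to $\mathcal A_r$. Approximate $\Phi^*g_0$ by metrics in the residual set and pull back by $\Phi^{-1}$. ∎

## 4. Proof of Theorem B

We use metrics that keep a large family of spherical harmonics as eigenfunctions. We arrange that one of them cancels another eigenfunction along an arc, and then perturb the cancellation.

### 4.1. The metrics and two families of eigenfunctions

Write $S^n=\{(z_1,z_2,x')\}\subset\mathbb C^2\times\mathbb R^{n-3}$. Put $s=|z_1|^2$, $\varphi_i=\arg z_i$, $\partial_i=\partial/\partial\varphi_i$ and $\Lambda_k=k(k+n-1)$. Let $\mathcal B$ be the Banach algebra of real power series $F=\sum F_js^j$ with $\|F\|=\sum|F_j|2^j<\infty$.

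For $\|W\|<\frac14$, put $a=W/(1+\sqrt{1+sW})$, so that $2a+sa^2=W$. Define the analytic metric $g_W$ by giving a covector $\xi$ the length
$$\big|\xi+a(s)\,\xi(\partial_2)\,\partial_1^\flat\big|,$$
where the norm and $\flat$ are those of the round metric. Since $\partial_1\perp\partial_2$, this change is unipotent and preserves the volume form. Hence
$$\Delta_W=\Delta_0+2a\,\partial_1\partial_2+sa^2\partial_2^2 .$$

**First family.** On functions of $z_1$ alone, $\Delta_W=\Delta_0$. We have
$$\Delta_0(z_1^ls^i)=z_1^l\big(4i(i+l)s^{i-1}-\Lambda_{l+2i}\,s^i\big).$$
So for even $k$ and $l=0,2,\dots,k$, there is an eigenfunction $z_1^lp_l(s)$ with eigenvalue $\Lambda_k$, where $p_l$ is a real polynomial of degree $(k-l)/2$ and $p_l(0)=1$. For real $z_1$, these functions are polynomials in $s$ vanishing at $0$ to the distinct orders $0,\dots,k/2$. Taking combinations of their real parts gives:

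$(*)$ *For each real polynomial $q$ of degree at most $k/2$, there is a real function $Z(z_1)$, even in $\varphi_1$, with $-\Delta_WZ=\Lambda_kZ$ for all $W$ and $Z=q(s)$ on $\{\varphi_1=0\}$.*

**Second family.** We have $|\nabla s|^2=4s(1-s)$, $\Delta_0s=4-2(n+1)s$ and $\nabla s\cdot\nabla(z_1z_2)^m=2m(1-2s)(z_1z_2)^m$. It follows that $\psi=(z_1z_2)^mF(s)$ satisfies $-\Delta_W\psi=\mu\psi$ exactly when
$$L_mF=(m^2W+\Lambda_{2m}-\mu)F, \tag{5}$$
where
$$L_mF=4s(1-s)F''+\big(4m(1-2s)+4-2(n+1)s\big)F'.$$

Let $\mathcal H_m$ be the $L^2$-closure of these $\psi$ with $F$ a polynomial. It is spanned by spherical harmonics, and on it $-\Delta_W=-\Delta_0+m^2W$.

Equation (5) has exponents $0$ and $-m$ at $s=0$, and boundedness of $\psi$ excludes the second. So every eigenvalue in $\mathcal H_m$ is simple there, and $F(0)\ne0$. Each one continues locally to an analytic function $\mu(W)$, with an eigenfunction $\psi(W)$ that is continuous in $C^2$. Moreover
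$$d\mu[\dot W]=\text{const}\int_0^1\dot W(s)\,s^m(1-s)^{m+\frac{n-3}2}F(s)^2\,ds, \tag{6}$$
with a positive constant.

Conversely, let $F$ be a real polynomial with no zeros in $|s|\le2$. Then $\psi$ has eigenvalue $\Lambda_k$ for
$$W[F]:=\frac{\Lambda_k-\Lambda_{2m}}{m^2}+\frac{L_mF}{m^2F},$$
provided $\|W[F]\|<\frac14$.

### 4.2. Creating handles

Call $u$ *$N$-linked* if it has at least $N$ nondegenerate critical points, and there are loops $\ell_1,\dots,\ell_N\subset\{u>0\}$ and $(n-2)$-spheres $\Sigma_1,\dots,\Sigma_N\subset\{u<0\}$ with $\operatorname{lk}(\ell_i,\Sigma_j)=\pm\delta_{ij}$. This condition is $C^2$-open, and it implies $b_1(\{u>0\})\ge N$.

**Lemma 4.** *Let $m,k$ be even. Let $F$ be a real polynomial with $F(0)=1$, $\deg F\le k/2-m$, no zeros in $|s|\le2$, and $\|W[F]\|<\frac14$. Let $Z$ be given by $(*)$ for $q=(s(1-s))^{m/2}F$. For each $N$ there is a polynomial $H$, depending only on $m$ and $N$, such that*
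$$u_\delta=\operatorname{Re}\big((z_1z_2)^m(F+\delta H)\big)-Z$$
*is $N$-linked for all small $\delta>0$. The threshold for $\delta$ is uniform over compact sets of such $F$.*

*Proof.* Near the arc $\Gamma=\{(\sqrt s,\sqrt{1-s},0):\frac14\le s\le\frac34\}$, use coordinates $(s,\varphi_1,w)$, where $w=(\varphi_1+\varphi_2,x')\in\mathbb R^{n-2}$. Then
$$u_\delta=(F+\delta H)(s)\,s^{m/2}(1-s-|x'|^2)^{m/2}\cos mw_1-Z(s,\varphi_1).$$
This is even in $\varphi_1$ and even in $w$. So $u_0$ and $du_0$ vanish on $\Gamma$, and the Hessian of $u_0$ there is block diagonal.

Its $s$-entry is zero, and its $w$-block is negative definite because $F>0$. Its trace with respect to $g_{W[F]}$ is $-\Lambda_ku_0=0$. So its $\varphi_1$-entry is positive. Hence, for some $\rho>0$,
$$u_0(s,\varphi_1,0)>0\quad(0<|\varphi_1|\le\rho),\qquad u_0(s,0,w)<0\quad(0<|w|\le\rho).$$

Choose $H$ so that $h=(s(1-s))^{m/2}H$ is $C^2$-close on $[\frac14,\frac34]$ to a rapidly oscillating cosine. Then $h$ has at least $N$ nondegenerate critical points there. For small $\delta>0$ they give nondegenerate critical points $(s,0,0)$ of $u_\delta$.

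There are also points $s_0<\sigma_0<s_1<\dots<s_N<\sigma_N$ in this interval with $H(s_i)>0>H(\sigma_i)$. Put
$$\ell_i=\partial\big([s_0,s_i]\times[-\rho,\rho]\big)\times\{0\},\qquad D_j=[\sigma_{j-1},\sigma_j]\times\{0\}\times\{|w|\le\rho\}.$$
For small $\delta>0$ we have $u_\delta>0$ on $\ell_i$ and $u_\delta<0$ on $\Sigma_j=\partial D_j$. The loop $\ell_i$ meets $D_j$ only when $i=j$, and then once and transversally. All the choices are locally uniform in $F$. ∎

### 4.3. Polynomials of small degree suffice

**Lemma 5.** *Let $R\in\mathcal B$ with $\|R\|<\eta$. There are real polynomials $P_m$ of degree at most $6\eta m$, with $P_m(0)=1$ and no zeros in $|s|\le2$, such that $R_m=P_m'/(mP_m)$ satisfies $R_m\to R$ and $R_m'/m\to0$ in $\mathcal B$.*

*Proof.* By a diagonal argument we may assume that $R=\sum r_js^j$ is a polynomial. Choose $\rho\in(2,3)$ with $\sum|r_j|\rho^j<\eta$. On the circle $\zeta=\rho e^{i\vartheta}$, the measure
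$$d\nu=\Big(6\eta-2\sum_jr_j\rho^{j+1}\cos(j+1)\vartheta\Big)\frac{d\vartheta}{2\pi}$$
is positive, is invariant under conjugation, and has mass $6\eta$. Expanding in powers of $s$ gives $\int(s-\zeta)^{-1}d\nu=R(s)$ for $|s|<\rho$.

Approximate $\nu$ weakly by measures $m^{-1}\sum\delta_{\zeta_i}$, with at most $6\eta m$ points on the circle, arranged in conjugate pairs. Put $P_m=\prod(1-s/\zeta_i)$. Then $R_m\to R$ locally uniformly in $|s|<\rho$, which gives both claims. ∎

Define
$$\Psi(c,R)=c+4(1-2s)R+4s(1-s)R^2 .$$
For $R=F'/(mF)$, the definition of $W[F]$ becomes
$$W[F]=\Psi\Big(\frac{\Lambda_k-\Lambda_{2m}}{m^2},R\Big)+\frac{4s(1-s)R'+(4-2(n+1)s)R}{m}. \tag{7}$$

Fix a small $c_0>0$, put $\eta=c_0/200$, and let
$$\mathcal V_0=\{\Psi(c,R):c_0<c<2c_0,\ \|R\|<\eta\}.$$
The map $(\dot c,\dot R)\mapsto\dot c+4(1-2s)\dot R$ is an isomorphism $\mathbb R\oplus\mathcal B\to\mathcal B$. So for small $c_0$ the inverse function theorem shows that $\mathcal V_0$ is open. It lies in the ball $\|W\|<3c_0$.

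### 4.4. Induction

Start with any $W_0\in\mathcal V_0$. For $j\ge1$ we construct:

- an open ball $\mathcal V_j$, centred at $W_j$ and of radius less than $2^{-j}$, with $\overline{\mathcal V_j}\subset\mathcal V_{j-1}$;
- even integers $m_j$ and $k_j$, both increasing in $j$;
- a branch $(\mu_j,\psi_j)$ in $\mathcal H_{m_j}$, defined on $\mathcal V_j$;
- a function $Z_j$ from $(*)$, with eigenvalue $\Lambda_{k_j}$.

They will satisfy:

**(i)** $\mu_i(W_j)=\Lambda_{k_i}$ for $1\le i\le j$;

**(ii)** $\operatorname{Re}\psi_j(W)-Z_j$ is $N_j$-linked for all $W\in\mathcal V_j$, where $N_j>f(\Lambda_{k_j})$.

Suppose stage $j$ is complete, and write $W_j=\Psi(c,R)$ as in the definition of $\mathcal V_0$. We first introduce parameters that will restore (i); none are needed when $j=0$.

The densities in (6) vanish at $s=0$ to the distinct orders $m_i$. So the differentials of the functions $R\mapsto\mu_i(\Psi(c,R))$, $i\le j$, are linearly independent. Choose polynomials $h_1,\dots,h_j$ with $h_i(0)=0$ such that the matrix of these differentials on $h_1',\dots,h_j'$ is invertible. Let $d\ge1$ bound their degrees, and put
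$$q_t=1+\sum t_ih_i,\qquad R_t=R+\frac{6\eta}{d}\,\frac{q_t'}{q_t},\qquad E(t)=\big(\mu_i(\Psi(c,R_t))-\Lambda_{k_i}\big)_{i\le j}.$$

Then $E(0)=0$ and $E'(0)$ is invertible. Take a small closed ball $K\subset\mathbb R^j$ about $0$ on which $q_t$ has no zeros in $|s|\le2$ and $\Psi(c,R_t)\in\mathcal V_j$. By Brouwer degree, every continuous map on $K$ that is uniformly close enough to $E$ has a zero.

For large even $m$, let $k$ be an even integer nearest to $m\sqrt{4+c}$. With $P_m$ from Lemma 5, put
$$F_t=P_m\,q_t^{\lfloor6\eta m/d\rfloor}.$$
Since $\sqrt{1+c/4}-1\ge c_0/10=20\eta$, we have $\deg F_t\le12\eta m\le k/2-m$ for large $m$. By (7), $W[F_t]\to\Psi(c,R_t)$ uniformly on $K$ as $m\to\infty$.

Fix a large $m=m_{j+1}$, with $k=k_{j+1}$. Then fix $N_{j+1}>f(\Lambda_k)$ and apply Lemma 4 to the compact family $F_t$. For small $\delta>0$, we have $W[F_t+\delta H]\in\mathcal V_j$ for all $t\in K$, and the map
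$$t\mapsto\big(\mu_i(W[F_t+\delta H])-\Lambda_{k_i}\big)_{i\le j}$$
has a zero $t_*$.

Put $W_{j+1}=W[F_{t_*}+\delta H]$. Let $(\mu_{j+1},\psi_{j+1})$ be the branch through $\big(\Lambda_k,(z_1z_2)^m(F_{t_*}+\delta H)\big)$, and take $Z_{j+1}$ from Lemma 4. Then (i) holds, and (ii) holds on a small ball $\mathcal V_{j+1}$. This completes the induction.

The $W_j$ converge to some $W\in\bigcap\mathcal V_j$. By continuity, $\mu_i(W)=\Lambda_{k_i}$ for every $i$. So $\operatorname{Re}\psi_i(W)-Z_i$ is an $N_i$-linked eigenfunction of $g_W$.

Its eigenspace contains $\operatorname{Re}z_1^{k_i}$, $\operatorname{Im}z_1^{k_i}$ and $p_0(s)$, which have no common zero. By parametric transversality, adding a generic small combination of them makes $0$ a regular value. The function remains $N_i$-linked. Finally, $g_W$ tends to the round metric as $c_0\to0$. ∎

## 5. Proof of Theorem C

We show that almost surely the Hessians at critical points are no worse than exponentially small in $\sqrt\lambda$. This is enough to replace the eigenfunction locally by a polynomial of degree $O(\sqrt\lambda)$.

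Let $k$ be a large integer and $1\le j\le k^n$. By Weyl's law and min–max, $c\le\lambda_j\le\lambda_{j+1}\le Ck^2$ uniformly in $t$. Write $A\preceq B$, or $B\succeq A$, if $A\le e^{Ck}B$ for all large $k$, with $C$ independent of $t$, $j$, $k$ and the points involved. Put $q=n+1$.

### 5.1. Analytic estimates

Near $p\in M$ we use as coordinates $y$ the orthogonal projection of $X-X(p)$ to the tangent plane. These coordinates are affine functions of $X$. Write $B(p,r)$ for the coordinate ball. All radii below are small and independent of $k$, $t$ and $p$.

We need two standard facts, for $\lambda\le Ck^2$.

**(F1)** *If a distribution $v$ on $M$ solves $(\Delta+\lambda)v=0$ in $B(p,r)$, it extends holomorphically to a complex ball of radius $r'(r)>0$, where $|v|\preceq\|v\|_{H^{-q}(M)}$.*

This is interior analytic regularity for the harmonic function $v(y)e^{\sqrt\lambda\tau}$ on $B(p,r)\times(-1,1)$.

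**(F2)** *There is $r_1>0$ such that, for each unit vector $e\in T_pM$, some solution $v$ in $B(p,r_1)$ has $dv_p(e)=1$ and $\|v\|_{C^2}\preceq1$.*

To see this, rotate $y$ so that $e$ points along the $y_1$-axis. Apply the linear Cauchy–Kovalevskaya theorem to $(\Delta+\partial_\tau^2)V=0$, with $V=0$ and $\partial_{y_1}V=e^{\sqrt\lambda\tau}$ on $y_1=0$. By uniqueness $V=v(y)e^{\sqrt\lambda\tau}$. Then normalize $v$.

**Lemma 6.** *Let $w=u_j$ or $w=u_j+u_{j+1}$. Let $T$ be a symmetric tensor distribution on $M$ with $\|T\|_{H^{-q-1}}\preceq1$. Suppose that*
$$T=dw\odot dG+\phi\,g_t\quad\text{on }B(p,r),$$
*where $w,G,\phi$ extend holomorphically to the complex ball of radius $r$ with bounds $\preceq1$, and $|dG(p)|\succeq1$. Then*
$$\max_{|\alpha|\le Ck}|\langle T,h_\alpha\rangle|\succeq1 .$$

*Proof.* Shrink $r$ so that the derivatives of $w$ and $G$ obey the same bounds.

*A point where $T$ is not too small.* We have $\|dw\|_{L^2}^2\ge c$. Apply (F1) and the two-constants theorem on complex lines through any point $x\in M$. For a small fixed $\rho<r/2$ and some $\vartheta\in(0,1)$, this gives
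$$\sup_{B(x,2\rho)}|dw|\preceq\Big(\sup_{B(x,\rho)}|dw|\Big)^{\vartheta}.$$
Using a chain of boundedly many balls, we find a point of $B(p,r/2)$ where $|dw|\succeq1$.

Restrict suitable components of $dw$ and $dG$ to the complex line through this point and $p$. We get two holomorphic functions on a disc of radius $r$. Each is $\preceq1$ on the disc, and each is $\succeq1$ at some point of the disc of radius $r/2$. By the Riesz representation, their logarithmic moduli have $L^1$-norm $O(k)$ on $[-r/2,r/2]$. So $|dw||dG|\succeq1$ at some $p'\in B(p,r/2)$.

For $n\ge2$, the trace-free part of $\xi\odot\xi'$ has squared norm at least $\frac12|\xi|^2|\xi'|^2$. Hence $|T(p')|\succeq1$.

*A polynomial test tensor.* For $h$ supported in the chart, write $\langle T,h\rangle=\int\sum T^{ab}h_{ab}\,dy$. Let $P^{ab}$ be the Taylor polynomial of $T^{ab}$ at $p'$ of degree $N_1k$. With $L=2\operatorname{diam}X(M)$, define on all of $M$
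$$\chi=\big(1-|X-X(p')|^2/L^2\big)^{N_2k},\qquad h=\chi\sum P^{ab}\,dy_a\odot dy_b .$$
Let $0\le\zeta\le1$ be a cutoff in the chart, supported within distance $r/8$ of $p'$ and equal to $1$ within distance $r/16$. Cauchy estimates give
$$\langle T,\zeta h\rangle\ge\int\zeta\chi\sum|T^{ab}|^2dy-e^{Ck}2^{-N_1k},$$
$$|\langle T,(1-\zeta)h\rangle|\le e^{C(1+N_1)k-cN_2k}.$$

We have $|T|\succeq1$ on a ball of radius $e^{-Ck}$ about $p'$. For any fixed $N_2$, also $\chi\ge\frac12$ on that ball when $k$ is large. So the integral is at least $e^{-C'k}$, with $C'$ independent of $N_1$ and $N_2$. Choosing first $N_1$ and then $N_2$ large gives $\langle T,h\rangle\succeq1$.

Finally, expanding $h$ in monomials in $X$ gives $h=\sum_{|\alpha|\le Ck}a_\alpha h_\alpha$ with $\sum|a_\alpha|\preceq1$. The lemma follows. ∎

### 5.2. Spectral gaps

**Lemma 7.** *For $\eta>0$, we have $\mathbb P(\lambda_{j+1}-\lambda_j<\eta)\preceq\eta$.*

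*Proof.* First, the spectrum is almost surely simple. Suppose $u,v$ are orthonormal eigenfunctions with the same eigenvalue $\lambda$. The trace-free part of $T_\lambda(u,v)$ is not identically zero, and the $h_\alpha$ span a dense subspace of the continuous symmetric tensors. So $M_{h_\alpha}$ is not scalar for some $\alpha$. Then two distinct analytic branches cross as $t_\alpha$ varies. On each coordinate line this happens at only countably many points, so Fubini's theorem applies.

Put $\gamma=\lambda_{j+1}-\lambda_j$. When the spectrum is simple, (1) gives $\partial_\alpha\gamma=-\langle T,h_\alpha\rangle$, where
$$T=T_{\lambda_{j+1}}(u_{j+1},u_{j+1})-T_{\lambda_j}(u_j,u_j)=d(u_{j+1}+u_j)\odot d(u_{j+1}-u_j)+\phi\,g_t .$$
Apply Lemma 6 with $G=u_{j+1}-u_j$, at a point where $|dG|$ is maximal. Almost surely,
$$\sum_{|\alpha|\le Ck}|\partial_\alpha\gamma|^2\succeq1. \tag{8}$$

Now vary a single coordinate $t_\alpha$. The sum $S_i=\lambda_0+\dots+\lambda_i$ is the minimum, over $(i+1)$-dimensional spaces of smooth functions, of the trace of the Dirichlet form relative to the $L^2$ form. The first two $t_\alpha$-derivatives of each of these two forms are bounded by a constant times the form itself. The same is therefore true of each trace. So for $i\le j+1$, the function $S_i$ is Lipschitz and semiconcave, with constants $O(k^{n+2})$.

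Since $\gamma=S_{j+1}-2S_j+S_{j-1}$, we get $\sup|\partial_\alpha\gamma|+\operatorname{Var}(\partial_\alpha\gamma)\preceq1$. Integration by parts gives
$$\int_{\{\gamma<\eta\}}|\partial_\alpha\gamma|^2dt_\alpha=\int_{-1}^1\partial_\alpha\gamma\;\partial_\alpha\min(\gamma,\eta)\,dt_\alpha\preceq\eta .$$
Integrate over the other coordinates, sum over the polynomially many $\alpha$ with $|\alpha|\le Ck$, and use (8). ∎

Let $\Omega_{j,k}$ be the event that both gaps adjacent to $\lambda_j$ are at least $e^{-C_1k}$. For a large fixed $C_1$, its complement has probability at most $e^{-k}$.

Near a point of $\Omega_{j,k}$, the function $u=u_j$, with a continuous choice of sign, depends smoothly on any $n$ of the parameters in a ball of radius $\succeq1$. On that ball its first two parameter derivatives are $\preceq1$ in $C^2(M)$. This follows by differentiating the eigenvalue equation and using the gap and elliptic estimates.

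### 5.3. Quantitative nondegeneracy

**Lemma 8.** *Let $t\in\Omega_{j,k}$ and $du_x=0$. There are $\alpha_1,\dots,\alpha_n$, with $|\alpha_i|\le Ck$, such that*
$$|\det(\partial_{\alpha_1}du_x,\dots,\partial_{\alpha_n}du_x)|\ge e^{-C_2k}. \tag{9}$$

*Proof.* Write $\lambda=\lambda_j$, and let $e\in T_xM$ be a unit vector. The distribution $D_e:v\mapsto dv_x(e)$ annihilates $u$. So there is $G\perp u$ with $(-\Delta-\lambda)G=D_e$, and the gap gives $\|G\|_{H^{-q}}\preceq1$. By (1),
$$\partial_\alpha du_x(e)=\langle T_\lambda(u,G),h_\alpha\rangle .$$

Take $v$ from (F2) at $x$. Let $\zeta$ be a cutoff supported in $B(x,r_1)$ and equal to $1$ on $B(x,r_1/2)$. The function $F=(-\Delta-\lambda)(\zeta v)$ vanishes on $B(x,r_1/2)$, and
$$1=D_e(\zeta v)=\langle G,F\rangle=\lambda^{-1}\int\langle dG,dF\rangle\,dV .$$
Hence $|dG(p)|\succeq1$ at some $p\notin B(x,r_1/2)$.

By (F1) and Lemma 6, $\max_{|\alpha|\le Ck}|\partial_\alpha du_x(e)|\succeq1$. This holds for every unit $e$. So the $n$ singular values of the matrix $(\partial_\alpha du_x)_{|\alpha|\le Ck}$ are all $\succeq1$. The Cauchy–Binet formula gives (9). ∎

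**Lemma 9.** *The probability that $t\in\Omega_{j,k}$ and $u_j$ has a critical point with $|\det\operatorname{Hess}u_j|\le\eta$ is $\preceq\eta$.*

*Proof.* There are polynomially many possible tuples in Lemma 8, so it suffices to treat one. Let $\sigma\in[-1,1]^n$ be the corresponding parameters, and freeze the others. Let $\mathcal Z$ be the set of pairs $(\sigma,x)$ such that $t\in\Omega_{j,k}$, $du_x=0$, (9) holds, and $|\det\operatorname{Hess}u(x)|\le\eta$.

Near each point of $\mathcal Z$, the equation $du_x=0$ defines a graph $\sigma=\sigma(x)$. Implicit differentiation gives $|\det D\sigma|\preceq\eta$ at points of $\mathcal Z$.

For fixed $x$, (9) and the bounds on parameter derivatives show that the points $\sigma$ with $(\sigma,x)\in\mathcal Z$ are $e^{-Ck}$-separated. So their number is $\preceq1$.

Partition $\mathcal Z$ into Borel pieces lying in such graphs. By the area formula, its projection to $[-1,1]^n$ has measure
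$$\preceq\eta\int_M\#\{\sigma:(\sigma,x)\in\mathcal Z\}\,dx\preceq\eta .$$
Now integrate over the frozen parameters. ∎

### 5.4. Counting

Take $\eta=e^{-C_3k}$ with $C_3$ large, and sum the probabilities over $j\le k^n$. By the Borel–Cantelli lemma, the following holds almost surely for all large $k$ and all $1\le j\le k^n$: the eigenvalue $\lambda_j$ is simple, and
$$|\det\operatorname{Hess}u_j|>e^{-C_3k}\quad\text{at every critical point of }u_j. \tag{10}$$
In particular, all nonconstant eigenfunctions are Morse.

By (F1), cover $M$ by a fixed number of balls $B(p,r/8)$ such that $V=\nabla_yu_j$ is holomorphic and $\preceq1$ on the complex ball of radius $r$. Let $P$ be the Taylor polynomial of $V$ of degree $Nk$. Then
$$\|V-P\|_{C^1(B(p,r/4))}\le e^{Ck}2^{-Nk}.$$

By (10), $|(DV)^{-1}|\preceq1$ at each zero of $V$ in $B(p,r/8)$. Also $|D^2V|\preceq1$ on $B(p,r/4)$. So these zeros are the centres of disjoint balls of radius $e^{-C_4k}$, on each of which $DV$ differs from its central value by less than a quarter of that value's least singular value. For a large constant $N$, the contraction principle gives a nondegenerate zero of $P$ in each ball.

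By Bézout's theorem, $P$ has at most $(Nk)^n$ nondegenerate zeros. Take $k=\lceil j^{1/n}\rceil$. For all large $j$, the function $u_j$ then has at most $Cj\le C'\lambda_j^{n/2}$ critical points. ∎
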